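\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{The excess of lattice points in algebraic ovals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper contains three results. The first is that the lattice point remainder of every algebraic oval, dilated by $R$, takes positive values larger than any multiple of $R^{1/2}$. If the boundary has algebraic coefficients, the gain is a power of $\log R$, and it occurs in every interval $[X,X+X^\delta]$ with $X$ large. K\"uhleitner, Nowak, Schoissengeier and Wooley gained a factor $(\log\log R)^{1/4}$ for the curve $|x|^3+|y|^3=1$, and their result for higher powers was conditional. The second result gains a power of $\log R$ for all powers, unconditionally. Both quantitative statements rest on the third result, a lower bound for several linear forms in algebraic numbers which does not involve the degree of the field that the numbers generate.
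\end{abstract}

\maketitle

\section{Introduction}
Omega theorems for lattice points are proved by making many terms of a trigonometric series point in one direction. By an \emph{oval} we mean a compact convex set $B\subset\R^2$, with the origin in its interior, whose boundary is real-analytic and has positive curvature everywhere. Its lattice point remainder is
\begin{equation}
P_B(R)=\#(RB\cap\Z^2)-\area(B)R^2 .
\end{equation}
Let $h(v)=\max_{y\in B}v\cdot y$ be the support function, and let $\kappa(v)$ be the curvature at the boundary point with outer normal $v$. Poisson summation associates to $R^{-1/2}P_B(R)$ the series
\begin{equation}\label{series}
\frac1\pi\sum_{v\in\Z^2\setminus\{0\}}\frac{\cos\left(2\pi h(v)R-\frac{3\pi}{4}\right)}{\kappa(v)^{1/2}|v|^{3/2}} .
\end{equation}
Dirichlet's box principle brings many of the numbers $h(v)R$ close to integers, whatever the frequencies $h(v)$ may be. Because of the phase $-\frac{3\pi}{4}$, this produces negative values. Nowak \cite{N85}, extending Hardy's theorem for the circle, proved that\footnote{$f=\Omega_+(g)$ means $\limsup f/g>0$, and $f=\Omega_-(g)$ means $\liminf f/g<0$.}
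\begin{equation}\label{nowak}
P_B(R)=\Omega_-\left(R^{1/2}(\log R)^{1/4}\right).
\end{equation}
For the circle, Lamzouri \cite{L26} has recently obtained negative values of the conjectured maximal order, using an additive form of Soundararajan's resonance method \cite{S08}.

Positive values call for inhomogeneous approximation, and hence for information about linear relations among the frequencies. For the circle the frequencies are square roots of integers. Here Corr\'adi and K\'atai \cite{CK67}, refining work of Gangadharan \cite{G61}, proved that
\begin{equation}\label{CK}
P_B(R)=\Omega_+\left(R^{1/2}\exp\left(\frac{c(\log\log R)^{1/4}}{(\log\log\log R)^{3/4}}\right)\right).
\end{equation}
For a general oval, algebraic or not, the best result we know of is Krupi\v cka's bound $\Omega_+(R^{1/2})$ from 1957 \cite{K57}; see the survey \cite[\S3.1]{IKKN}.

Call $B$ \emph{algebraic} if its boundary lies in the zero set of a non-zero real polynomial, and \emph{defined over $\Qbar$} if this polynomial can be taken to have algebraic coefficients. The tangents of an algebraic oval lie on the dual curve, so there is a non-zero ternary form $\Theta$ with
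\begin{equation}\label{dual}
\Theta(v,h(v))=0,\qquad v\in\R^2 .
\end{equation}
If $B$ is defined over $\Qbar$, we multiply by conjugates so that $\Theta$ has integer coefficients, and we write $g$ for its degree in the last variable. For a boundary lying on a curve of degree $d$ over $\Q$, one may take $g\le d(d-1)$.

\begin{theorem}\label{oval_theorem}
Every algebraic oval $B$ satisfies
\begin{equation}\label{unbounded}
\limsup_{R\to\infty}\frac{P_B(R)}{R^{1/2}}=+\infty .
\end{equation}
Suppose that $B$ is defined over $\Qbar$, and fix $0<\delta<1$ and a sign $\pm$. For all large $X$ there is $R\in[X,X+X^\delta]$ with
\begin{equation}\label{power}
\pm P_B(R)>R^{1/2}(\log R)^{\frac{1}{12g+17}} .
\end{equation}
\end{theorem}

\begin{rem}
The gain in \eqref{power} is of larger order than that in \eqref{CK}. It falls short of the exponent $\frac14$ which \eqref{nowak} suggests, and our method does not reach that exponent. For ovals not defined over $\Qbar$ we prove no rate in \eqref{unbounded}.
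\end{rem}

The proof begins with the observation that the support function of a closed oval has a branch point off the real line. We use this point to find many linearly independent frequencies, adapting the ramification argument of Dvornicich and Zannier \cite{DZ94}.

Next consider sums of two $k$th powers, where $k\ge3$ is an integer. The Lam\'e disc $B_k=\{|x|^k+|y|^k\le1\}$ has four flat points. These contribute a second main term, found by Kr\"atzel (see \cite{K88}), and the remainder $P_k$ is defined by
\begin{equation}\label{lame_def}
\#(RB_k\cap\Z^2)=\area(B_k)R^2+\beta_kR^{1-\frac1k}\sum_{n\ge1}\frac{\sin\left(2\pi nR-\frac{\pi}{2k}\right)}{n^{1+\frac1k}}+P_k(R),
\end{equation}
where $\beta_k=16\,k^{1/k}\,\Gamma(1+\frac1k)(2\pi)^{-1-1/k}$. Kr\"atzel showed that $P_k(R)=\Omega_\pm(R^{1/2})$, and Nowak \cite{N97} proved the analogue of \eqref{nowak}. K\"uhleitner, Nowak, Schoissengeier and Wooley \cite{KNSW} obtained
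\begin{equation}
P_3(R)=\Omega_+\left(R^{1/2}(\log\log R)^{1/4}\right).
\end{equation}
For $k>3$ they proved a similar bound under the hypothesis that a certain set of algebraic numbers has a large subset which is linearly independent over $\Q$. We need no hypothesis, and we replace the iterated logarithm by a single one.

\begin{theorem}\label{lame_theorem}
Fix $k\ge3$, $0<\delta<1$ and a sign $\pm$. For all large $X$ there is $R\in[X,X+X^\delta]$ with
\begin{equation}
\pm P_k(R)>R^{1/2}(\log R)^{\frac{1}{12k(k-1)+17}} .
\end{equation}
\end{theorem}

The iterated logarithms in the earlier work come from Liouville's inequality. A field generated by $N$ algebraic numbers of bounded degree may have degree exponential in $N$, so taking a norm gives only a doubly exponential lower bound for a linear form in these numbers. Schmidt's subspace theorem gives a much better exponent, but with a constant that depends ineffectively on the numbers. We do not improve the bound for a single form. For our purposes it is enough to show that many independent forms cannot be small at once.

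\begin{theorem}\label{forms_theorem}
Let $\nu,H\ge2$, with $\nu$ an integer. Let $\alpha_1,\dots,\alpha_N\in\C$ be algebraic integers whose degrees sum to at most $\nu$, and whose conjugates have absolute value at most $H$. Suppose that the numbers
\[
z_l=\sum_{i=1}^Na_{li}\alpha_i,\qquad a_{li}\in\Z,\quad |a_{li}|\le H,\qquad 1\le l\le n,
\]
are linearly independent over $\Q$. Then, with an effective absolute constant $C$,
\begin{equation}\label{forms_bound}
\log\max_l|z_l|\ge-C\nu^2\left(5\nu^3\right)^{\nu/n}\left(\nu\log\nu+\log H\right).
\end{equation}
\end{theorem}

When the $\alpha_i$ have bounded degree and $n\gg N$, the right side of \eqref{forms_bound} is polynomial in $N$. The proof uses an interpolation determinant in the sense of Laurent \cite{L91}, together with Philippon's zero estimate \cite{P86}. Although the $z_l$ are known to be small in only one embedding, the determinant is small in a proportion at least $1/\nu$ of all embeddings.

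\section*{Notation and conventions}
We put $e(x)=e^{2\pi ix}$, $x_+=\max(x,0)$ and $\widehat f(\xi)=\int f(y)e(-\xi\cdot y)\,dy$. Outside Section \ref{forms_section}, $B$ is a fixed oval or Lam\'e disc, $P$ is the corresponding remainder $P_B$ or $P_k$, and implied constants may depend on $B$ and $\delta$. The letter $C$ denotes a constant which may change from line to line. The \emph{house} of an algebraic number is the largest absolute value of its conjugates.

\section{The resonance method}\label{resonance_section}
Let $\cV$ be a finite set. Given positive numbers $a_v$ and $\lambda_v$ for $v\in\cV$, put
\begin{equation}\label{def_F}
F(R)=\sum_{v\in\cV}a_v\cos\left(2\pi\lambda_vR-\tfrac{3\pi}{4}\right).
\end{equation}
We say that a set $\cM=\{\omega_1,\dots,\omega_N\}$ of the frequencies $\lambda_v$ is \emph{$\eps$-separated} if
\begin{enumerate}
\item[a.] $|c\cdot\omega|\ge\eps$ for every non-zero $c\in\{0,\pm1,\pm2\}^N$, where $\omega=(\omega_1,\dots,\omega_N)$;
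\item[b.] every $\lambda_v$ is at least $\eps$, and every $|\lambda_v-\omega_j|$ is either $0$ or at least $\eps$.
\end{enumerate}

Our resonator is built from a Riesz product, as in the proof of Kronecker's theorem by Bohr and Jessen \cite{BJ32}; compare \cite{G61,CK67}. Fix a sign and $0<\eta\le\frac12$, and expand
\[
\prod_{j=1}^N\left(1\pm2\eta\cos\left(2\pi\omega_jR-\tfrac{3\pi}{4}\right)\right)=\sum_{c\in\{0,\pm1\}^N}r(c)\,e((c\cdot\omega)R).
\]
Here $r(c)=(\pm\eta)^{\|c\|_1}e(-\frac38\sum c_j)$, and $\sum|r(c)|\le2^N$. For $\Lambda\ge\max(1,2\omega_1,\dots,2\omega_N)$ set
\begin{equation}
W(R)=\sum_c r(c)\left(1-\frac{|c\cdot\omega|}{\Lambda}\right)_+e((c\cdot\omega)R).
\end{equation}
This is the convolution of the product with a Fej\'er kernel, so $W\ge0$. Fix a smooth $w\ge0$ supported in $[0,1]$ with $\int w=1$. Let $Y=X^\delta$ and define
\begin{equation}
\E[f]=\int f(R)\,W(R)\,w\left(\frac{R-X}{Y}\right)\frac{dR}{Y}.
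\end{equation}
For real $f$ we have
\begin{equation}\label{basic}
\E[f]\le\E[1]\sup_{X\le R\le X+Y}f(R).
\end{equation}

\begin{lemma}\label{resonator_lemma}
If $\cM$ is $\eps$-separated, then the following hold.
\begin{enumerate}
\item[i.] \emph{Total mass.} $\E[1]=1+O\left(2^N/(\eps Y)\right)$.
\item[ii.] \emph{Bias.}
\[
\pm\E[F]\ge\frac\eta2\sum_{\lambda_v\in\cM}a_v-\left(\eta^2+O\left(\frac{2^N}{\eps Y}\right)\right)\sum_{v\in\cV}a_v .
\]
\item[iii.] \emph{High frequencies.} For fixed $\beta\in\R$ and $A>0$, and all $|t|\ge2\Lambda$,
\[
\E\left[R^\beta e(tR)\right]\ll_{\beta,A}2^NX^\beta(Y|t|)^{-A}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Integration by parts gives, for $t\ne0$,
\begin{equation}\label{parts}
\int R^\beta e(tR)\,w\left(\frac{R-X}{Y}\right)\frac{dR}{Y}\ll_{\beta,A}X^\beta(Y|t|)^{-A}.
\end{equation}
This proves i.\ by condition a., and it proves iii.\ because the frequencies of $W$ lie in $[-\Lambda,\Lambda]$.

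For ii., write the cosine of frequency $\lambda_v$ as the real part of $e(\frac38-\lambda_vR)$ and expand $W$. By \eqref{parts}, the terms with $|c\cdot\omega-\lambda_v|\ge\frac\eps2$ contribute $O(2^N/(\eps Y))$. By condition a., at most one $c$ remains. If $\lambda_v=\omega_j$, this $c$ is the $j$th unit vector, and its contribution is $\pm\eta(1-\omega_j/\Lambda)$. If $\lambda_v\notin\cM$, condition b.\ forces $\|c\|_1\ge2$, and the contribution is at most $\eta^2$ in absolute value. Now sum over $v$.
\end{proof}

\subsection{Expectation of the remainder}
Fix $0<s_0<1$ such that $B$ contains the disc of radius $3s_0$ about the origin, and put $V=2\Lambda/s_0$. From now on $\cV$ is the set of $v\in\Z^2$ with $0<|v|\le V$, where for a Lam\'e disc we omit the vectors on the axes. In \eqref{def_F} we take
\[
\lambda_v=h(v),\qquad a_v=\pi^{-1}\kappa(v)^{-1/2}|v|^{-3/2}.
\]
For an oval $\kappa(v)\asymp1$. For $B_k$, the boundary point $y$ with normal $v=(m,n)$ satisfies $|y_1/y_2|^{k-1}=|m/n|$, and
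\begin{equation}\label{lame_curvature}
\kappa(v)\asymp|y_1y_2|^{k-2}\gg\frac{\min(|m|,|n|)}{|v|}.
\end{equation}
In both cases, therefore,
\begin{equation}\label{amplitudes}
a_v\gg|v|^{-3/2},\qquad\sum_{v\in\cV}a_v\ll\Lambda^{1/2}.
\end{equation}

\begin{lemma}\label{transfer_lemma}
Suppose that $2^N\le X$ and $\E[1]\le2$. Then
\[
\E\left[R^{-1/2}P(R)\right]=\E[F]+O\left(\Lambda^CX^{-1/2}\right).
\]
\end{lemma}

\begin{proof}
The function $y\mapsto\E[R^{-1/2}\one_{RB}(y)]$ is continuous and compactly supported. Poisson summation gives
\begin{equation}\label{poisson}
\E\left[R^{-1/2}\left(\#(RB\cap\Z^2)-\area(B)R^2\right)\right]=\sum_{v\ne0}\E\left[R^{3/2}\,\widehat{\one_B}(Rv)\right],
\end{equation}
provided that the right side converges absolutely, as we now check.

Let $|v|>V$, and let $\ell(s)$ be the length of the chord $\{y\in B:v\cdot y=s|v|\}$. Then
\[
\widehat{\one_B}(Rv)=\int\ell(s)\,e(-R|v|s)\,ds .
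\]
Take a smooth $\chi$ equal to $1$ on $[-s_0,s_0]$ and supported in $[-2s_0,2s_0]$. The boundary of $B$ has Lipschitz second derivative, and the chords with $|s|\le2s_0$ meet it at angles bounded away from $0$. Thus $\chi\ell$ has bounded third derivative, uniformly in $v$, and its part of the integral is $O((R|v|)^{-3})$. On the support of $(1-\chi)\ell$ we have $|v||s|\ge2\Lambda$, so part iii.\ of Lemma \ref{resonator_lemma} applies. Hence
\[
\E\left[R^{3/2}\,\widehat{\one_B}(Rv)\right]\ll_A X^{-3/2}|v|^{-3}+X^{5/2}(Y|v|)^{-A}.
\]
With $A$ large in terms of $\delta$, the terms $|v|>V$ of \eqref{poisson} sum absolutely to $O(X^{-1})$.

For $v\in\cV$ the divergence theorem gives
\[
\widehat{\one_B}(Rv)=\frac{i}{2\pi R|v|^2}\int_{\partial B}(v\cdot\mathbf n(y))\,e(-Rv\cdot y)\,ds(y),
\]
where $\mathbf n$ is the outer unit normal. The phase is stationary at the two points with normals $\pm v$, and we obtain
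\begin{equation}\label{stationary}
\widehat{\one_B}(Rv)=\frac{1}{2\pi(R|v|)^{3/2}}\left(\frac{e(\frac38-Rh(v))}{\kappa(v)^{1/2}}+\frac{e(Rh(-v)-\frac38)}{\kappa(-v)^{1/2}}\right)+O\left(\frac{|v|^C}{R^2}\right).
\end{equation}
For an oval this is classical. For $B_k$, localize smoothly to arcs about the two points, of length a small multiple of $1/|v|$. These arcs avoid the axes, the boundary has bounded derivatives of each order on them, and the curvature there is $\gg1/|v|$ by \eqref{lame_curvature}. The error in the method of stationary phase is therefore polynomial in $|v|$. On the rest of the boundary, convexity shows that the derivative of $v\cdot y$ is $\gg|v|^{-C}$, and one integration by parts suffices. Summing \eqref{stationary} over the symmetric set $\cV$ gives $\E[F]+O(\Lambda^CX^{-1/2})$.

For $B_k$ the axes remain. For $t\ge1$, expansion at the endpoints $x=\pm1$ gives
\[
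\widehat{\one_{B_k}}(t,0)=2\int_{-1}^1(1-|x|^k)^{1/k}e(-tx)\,dx=\frac{\beta_k}{4}\,\frac{\sin\left(2\pi t-\frac{\pi}{2k}\right)}{t^{1+1/k}}+O(t^{-2}).
\]
So the four half-axes reproduce the terms $n\le V$ of the series in \eqref{lame_def}, with error $O(X^{-1/2})$ in \eqref{poisson}. The terms $n>V$ of that series have expectation $O(X^{-1})$, by part iii.\ of Lemma \ref{resonator_lemma}.
\end{proof}

\section{Small values of several linear forms}\label{forms_section}
In this section we prove Theorem \ref{forms_theorem}. Implied constants are absolute unless a dependence is indicated. We first record the consequence that will be used.

\begin{cor}\label{separation_cor}
Let $g,U\ge2$. Let $\omega_1,\dots,\omega_N$ be linearly independent over $\Q$, each a root of a non-zero integer polynomial of degree at most $g$ with coefficients at most $U$ in absolute value. Then some subset of at least $N/(6g+1)$ of the $\omega_j$ satisfies condition a.\ of Section \ref{resonance_section}, with
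\[
\log(1/\eps)\ll_gN^{3g+\frac72}\log(NU).
\]
\end{cor}

\begin{proof}
Let $n$ be the dimension of the space spanned by the vectors $c\in\{0,\pm1,\pm2\}^N$ with $|c\cdot\omega|<\eps$. Suppose that $n\ge\frac{6g}{6g+1}N$, and choose independent vectors $c^{(1)},\dots,c^{(n)}$ of this kind. Let $q_j$ be the leading coefficient of the polynomial of $\omega_j$. Then $\alpha_j=q_j\omega_j$ is an algebraic integer of house at most $2U$. The numbers
\[
z_l=q_1\cdots q_N\,(c^{(l)}\cdot\omega)
\]
are linearly independent over $\Q$ and at most $U^N\eps$ in absolute value. Theorem \ref{forms_theorem} applies with $\nu=gN$ and $H=2U^N$. As $\nu/n\le g+\frac16$, it gives $\log(1/\eps)\le C(g)N^{3g+7/2}\log(NU)$.

For any smaller $\eps$ we therefore have $N-n>N/(6g+1)$. The space has a complement spanned by $N-n$ unit vectors, and the corresponding $\omega_j$ form the required subset.
\end{proof}

We use the following case of Philippon's zero estimate \cite{P86}; see \cite[Theorem 5.1]{W00}, applied to the group $\mathbb G_a^d$.

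\begin{lemma}[Zero estimate]\label{zero_lemma}
Let $d,D\ge1$, and let $\Sigma\subset\C^d$ be a finite set containing $0$. Write $\Sigma[d]$ for the set of sums of $d$ elements of $\Sigma$. If a non-zero polynomial of total degree at most $D$ vanishes on $\Sigma[d]$, then there is a linear subspace $E\ne\C^d$ such that $\Sigma$ meets at most $D^{d-\dim E}$ cosets of $E$.
\end{lemma}

\subsection{Encoding the embeddings}
Adopt the hypotheses of Theorem \ref{forms_theorem}. Put $z=(z_1,\dots,z_n)$ and $\eps=\max|z_l|$. We may assume that $\eps<1$. Let $K\subset\C$ be the Galois closure of $\Q(\alpha_1,\dots,\alpha_N)$, with ring of integers $O_K$ and Galois group $G$.

\begin{lemma}\label{encoding_lemma}
There are integers $n\le\rho\le\nu$ and $1\le q\le\nu!$, an $n\times\rho$ matrix $A$ over $O_K$, and vectors $b_\sigma\in\{0,1\}^\rho$ for $\sigma\in G$, with the following properties.
\begin{enumerate}
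\item[i.] $A$ has rank $n$, and its entries have house at most $H_1=\nu^{2\nu}H^2$.
\item[ii.] $\sigma(A)b_\sigma=qz$ for every $\sigma\in G$.
\item[iii.] If $c\in\Z^\rho$ is non-zero, then $c\cdot b_\sigma\ne0$ for at least $|G|/\nu$ elements $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be the set of pairs $(i,\beta)$ with $\beta$ a conjugate of $\alpha_i$, so that $|J|\le\nu$. Define a matrix $\tilde A$ and vectors $\tilde b_\sigma\in\{0,1\}^J$ by
\[
\tilde A_{l,(i,\beta)}=a_{li}\beta,\qquad \tilde b_\sigma(i,\beta)=\one\{\sigma\beta=\alpha_i\}.
\]
Then $\sigma(\tilde A)\tilde b_\sigma=z$. Let $\rho$ be the dimension of the span of the $\tilde b_\sigma$. Choose $\rho$ coordinates onto which this span projects isomorphically, and let $b_\sigma$ be the projection of $\tilde b_\sigma$. Apply Cramer's rule to a basis chosen from the $\tilde b_\sigma$. It gives an integer $1\le q\le\rho!$ and an integer matrix $Q$, with entries at most $\rho!$ in absolute value, such that $q\tilde b_\sigma=Qb_\sigma$ for all $\sigma$.

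Put $A=\tilde AQ$. Property ii.\ and the bound in i.\ follow. The column space of $A$ contains every vector $Ab_\sigma=q\sigma^{-1}(z)$. Since the $z_l$ are linearly independent over $\Q$, the matrix $(\sigma z_l)_{l,\sigma}$ has rank $n$. Hence $A$ has rank $n$, and $n\le\rho$.

For iii., the function $f(\sigma)=c\cdot b_\sigma$ is not identically zero, because the $b_\sigma$ span $\Q^\rho$. It lies in the span of the functions $\sigma\mapsto\tilde b_\sigma(i,\beta)$. This span has dimension at most $\nu$, and it is stable under right translation since $\tilde b_{\sigma\tau}(i,\beta)=\tilde b_\sigma(i,\tau\beta)$. So all translates of $f$ are linear combinations of at most $\nu$ of them. The supports of these translates cover $G$, and each has the same size as the support of $f$.
\end{proof}

\subsection{Choice of the interpolation points}
Set
\begin{equation}
L=\left\lfloor(5\nu^3)^{\frac\nu n-1}\right\rfloor+1,\qquad D=4\nu^3L,\qquad S=5\nu^3L .
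\end{equation}
Since $L^n>(5\nu^3)^{\rho-n}$, we have
\begin{equation}\label{surplus}
L^\rho>S^{\rho-n}.
\end{equation}
Let $E_0\subset\C^\rho$ be the row space of $A$. To prepare for Lemma \ref{zero_lemma} we pass to an extremal subspace, a device familiar from the theory of linear forms in logarithms \cite{PW88}.

Consider pairs $(E,T)$, where $E\supset E_0$ is a complex subspace and $T$ is the intersection of $\{0,\dots,L-1\}^\rho$ with a coset of $E$. Choose a pair for which
\[
|T|\,S^{-\dim(E/E_0)}
\]
is largest. The choice $E=\C^\rho$ and \eqref{surplus} show that the maximum exceeds $1$, so $|T|\ge2$. Translating $T$, we may assume that
\[
0\in T\subset E\cap\Z^\rho\cap(-L,L)^\rho .
\]
By maximality, if $E_0\subset E'\subset E$, then each coset of $E'$ contains at most $|T|S^{-\dim(E/E')}$ points of $T$. Thus
\begin{equation}\label{spread}
T\text{ meets at least }S^{\dim(E/E')}\text{ cosets of }E'.
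\end{equation}
In particular $T$ spans $E$ modulo $E_0$. Let $d=\dim(E/E_0)$, and let $c_1,\dots,c_d\in T$ be a basis modulo $E_0$.

The vectors $c_1,\dots,c_d$ and the rows $A_1,\dots,A_n$ of $A$ form a basis of $E$. Let $\gamma$ be a non-zero maximal minor of the matrix with these rows. There are linear forms $x_j,y_l$ on $E$ such that
\begin{equation}\label{cramer}
\gamma c=\sum_{j=1}^dx_j(c)c_j+\sum_{l=1}^ny_l(c)A_l,\qquad c\in E .
\end{equation}
By Cramer's rule, $\gamma$ and the values of $x_j$ and $y_l$ on $T$ are elements of $O_K$ of house at most
\[
H_2=(\nu LH_1)^\nu .
\]
The map $x=(x_1,\dots,x_d)$ identifies $E/E_0$ with $\C^d$. Put
\[
t_\sigma=(c_1\cdot b_\sigma,\dots,c_d\cdot b_\sigma)\in\Z^d .
\]
Apply $\sigma$ to \eqref{cramer} and take the product with $b_\sigma$. Part ii.\ of Lemma \ref{encoding_lemma} gives
\begin{equation}\label{hyperplanes}
\left|t_\sigma\cdot\sigma(x(c))-(c\cdot b_\sigma)\,\sigma(\gamma)\right|\le q\nu H_2\eps\le H_2^2\eps,\qquad c\in T,\ \sigma\in G .
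\end{equation}
Since $c\cdot b_\sigma$ is a small integer, the points $\sigma(x(c))$ lie close to a few parallel hyperplanes whenever $t_\sigma\ne0$.

\subsection{The determinant}
\begin{proof}[Proof of Theorem \ref{forms_theorem}]
Put $H_3=2\nu^3LH_2^2$. We will show that
\begin{equation}\label{goal}
\log(1/\eps)\le4\nu D\log H_3 .
\end{equation}
This suffices, since $D\le2(5\nu^3)^{\nu/n}$ and $\log H_3\ll\nu(\nu\log\nu+\log H)$.

Suppose first that $d=0$, and take a non-zero $c\in T$. By \eqref{hyperplanes} and part iii.\ of Lemma \ref{encoding_lemma}, we have $|\sigma(\gamma)|\le H_2^2\eps$ for at least $|G|/\nu$ elements $\sigma$. Hence
\[
1\le\prod_\sigma|\sigma(\gamma)|\le H_2^{2|G|}\eps^{|G|/\nu},
\]
which implies \eqref{goal}.

Now let $d\ge1$ and $\Sigma=x(T)$. As $D<S$, Lemma \ref{zero_lemma} and \eqref{spread} show that no non-zero polynomial of degree at most $D$ vanishes on $\Sigma[d]$. Put $m=\binom{D+d}{d}$. There are therefore points $u_1,\dots,u_m\in\Sigma[d]$ such that
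\[
\Delta=\det\left(u_i^\mu\right)_{|\mu|\le D,\ 1\le i\le m}
\]
is a non-zero element of $O_K$. Here the rows are indexed by the monomials $Z^\mu$ in $Z_1,\dots,Z_d$. The coordinates of the $u_i$ have house at most $\nu H_2\le H_3$, and $m\le(d+1)^D\le H_3^D$. Hence
\begin{equation}\label{trivial}
|\sigma(\Delta)|\le H_3^{2Dm}\qquad\text{for all }\sigma\in G .
\end{equation}

Call $\sigma$ \emph{good} if $c_1\cdot b_\sigma\ne0$. At least $|G|/\nu$ elements are good. For such a $\sigma$ consider the polynomial
\[
Q_\sigma(Z)=\prod_{|j|<\nu^2L}\left(t_\sigma\cdot Z-j\sigma(\gamma)\right),
\]
of degree $s=2\nu^2L-1$. At each point $\sigma(u_i)$, every factor is at most $H_3$ in absolute value. Moreover $u_i=x(c)$, where $c$ is a sum of $d$ elements of $T$, so that $|c\cdot b_\sigma|<\nu^2L$. By \eqref{hyperplanes}, the factor with $j=c\cdot b_\sigma$ is at most $\nu H_2^2\eps\le H_3\eps$. Thus
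\[
|Q_\sigma(\sigma(u_i))|\le H_3^s\eps,\qquad 1\le i\le m.
\]

In the determinant $\sigma(\Delta)$, replace each monomial $Z^\mu$ with $\mu_1\ge s$ by $Z^\mu Z_1^{-s}Q_\sigma(Z)$. This polynomial has degree at most $D$. It equals $(c_1\cdot b_\sigma)^sZ^\mu$ plus terms of lower degree in $Z_1$. The change of rows is therefore triangular, and it multiplies the determinant by a non-zero rational integer. The number of rows replaced is
\[
\binom{D-s+d}{d}=m\prod_{i=1}^d\left(1-\frac{s}{D+i}\right)\ge m\left(1-\frac{ds}{D}\right)\ge\frac m2,
\]
and the entries of these rows are now at most $H_3^D\eps$. Hence
\begin{equation}\label{small}
|\sigma(\Delta)|\le H_3^{2Dm}\eps^{m/2}\qquad\text{for good }\sigma .
\end{equation}
Combining \eqref{trivial} and \eqref{small}, we find that
\[
1\le\prod_{\sigma\in G}|\sigma(\Delta)|\le H_3^{2Dm|G|}\,\eps^{m|G|/(2\nu)},
\]
which is \eqref{goal}.
\end{proof}

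\section{Large values of the remainder}
It remains to find many linearly independent frequencies. They are supplied by the following proposition, which is proved in Section \ref{ramification_section}.

\begin{proposition}\label{independence_prop}
Let $\Phi\in\C[t,x]$ be irreducible and of positive degree in $x$. Suppose that the extension of $\C(t)$ defined by $\Phi$ is ramified over a point $\xi\in\C\setminus\Q$. Let $I\subset\R$ be a non-empty open interval, and let $f:I\to\C$ satisfy $\Phi(t,f(t))=0$. For large $M$ there are
\[
\gg_{\Phi,I}\frac{M^2}{(\log M)^2}
\]
vectors $(m,n)\in\Z^2$ of length at most $M$, with $n>0$ and $m/n\in I$, such that the numbers $f(m/n)$ are linearly independent over $\Q$.
\end{proposition}

\begin{lemma}\label{branch_lemma}
The function $f(t)=h(t,1)$ satisfies the hypotheses of Proposition \ref{independence_prop} for some $\Phi$. We may take $I=\R$ if $B$ is an algebraic oval, and $I=(0,\infty)$ if $B=B_k$.
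\end{lemma}

\begin{proof}
In both cases $f$ is algebraic and real-analytic on $I$, so it satisfies an irreducible equation. We show that there is a branch point in the upper half-plane.

Let $B$ be an oval, and suppose there is none. Then $f$ continues from $\R$ to a meromorphic function on the upper half-plane. For $t>0$, homogeneity gives
\begin{equation}\label{infinity}
f(t)=t\,h(1,1/t).
\end{equation}
Since $s\mapsto h(1,s)$ is analytic at $0$, the right side extends holomorphically to some region $|t|>t_0$. Continuation along a large semicircle shows that \eqref{infinity} also holds for real $t<-t_0$. There the left side is positive and the right side is negative, a contradiction.

For $B_k$, H\"older's inequality gives
\begin{equation}\label{lame_support}
h(m,n)=\left(|m|^{q}+|n|^{q}\right)^{1/q},\qquad q=\frac{k}{k-1}.
\end{equation}
Continue $f(t)=(1+t^q)^{1/q}$ along the unit circle from $1$ towards $\xi=e^{i\pi/q}$, which lies in the upper half-plane. The function $1+t^q$ has a simple zero at $\xi$, and $1/q$ is not an integer. So $\xi$ is a branch point.
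\end{proof}

\begin{proof}[Proof of Theorems \ref{oval_theorem} and \ref{lame_theorem}]
Let $M$ be large and put $\Lambda=2M\max_{|u|=1}h(u)$, so that $M\le V\ll M$. For $n>0$ we have $h(m,n)=nf(m/n)$. By Proposition \ref{independence_prop} and Lemma \ref{branch_lemma}, there is a set $\cM_0$ of $\asymp M^2/(\log M)^2$ frequencies $h(v)$, with $v\in\cV$ and $|v|\le M$, which is linearly independent over $\Q$.

Suppose that $\cM\subset\cM_0$ is $\eps$-separated, of size $N\asymp M^2/(\log M)^2$, and that $X$ is so large that
\begin{equation}\label{X_large}
2^N\le X,\qquad \frac{2^N}{\eps Y}\le\frac1M,\qquad \Lambda^CX^{-1/2}\le1,
\end{equation}
with $C$ as in Lemma \ref{transfer_lemma}. Then $\frac12\le\E[1]\le2$. Lemmas \ref{resonator_lemma} and \ref{transfer_lemma}, together with \eqref{amplitudes}, give constants $C_1,C_2>0$ such that
\[
\pm\E\left[R^{-1/2}P(R)\right]\ge C_1\eta NM^{-3/2}-C_2\eta^2M^{1/2}-O(1).
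\]
Take $\eta=C_1N/(2C_2M^2)$, which is less than $\frac12$ for large $M$. By \eqref{basic}, there is $R\in[X,X+X^\delta]$ with
\begin{equation}\label{large_value}
\pm R^{-1/2}P(R)\gg\frac{N^2}{M^{7/2}}\gg\frac{M^{1/2}}{(\log M)^4}.
\end{equation}

For fixed $M$, linear independence shows that $\cM_0$ is itself $\eps$-separated for some $\eps>0$. Then \eqref{X_large} holds for all large $X$. Since $M$ is arbitrary, this proves \eqref{unbounded}.

Now let $B$ be an oval defined over $\Qbar$. We may remove from $\Theta$ in \eqref{dual} any factor not involving the last variable, and then $\Theta(v,\cdot)$ is a non-zero polynomial for every $v\ne0$. So each $h(v)$ with $v\in\cV$ is a root of a non-zero integer polynomial of degree at most $g$, with coefficients $O(M^C)$. The same holds for $B_k$ with $g=k(k-1)$. Indeed, by \eqref{lame_support}, $h(m,n)$ is an algebraic integer of house $O(M)$, and its $k$th power lies in $\Q(|m/n|^{1/(k-1)})$.

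Put $\eps=\exp(-M^{6g+8})$. Since $|\cM_0|^{3g+7/2}\log M=o(M^{6g+8})$, Corollary \ref{separation_cor} gives a set $\cM\subset\cM_0$ with $|\cM|\ge|\cM_0|/(6g+1)$ which satisfies condition a. Condition b.\ holds because $h(v)\gg1$ and because, by Liouville's inequality, two distinct frequencies differ by $\gg M^{-C}$. Given large $X$, choose
\[
M=\left(\tfrac\delta2\log X\right)^{\frac1{6g+8}} .
\]
Then $Y=\eps^{-2}$, and \eqref{X_large} holds. The right side of \eqref{large_value} is
\[
\gg(\log X)^{\frac{1}{12g+16}}(\log\log X)^{-4},
\]
which proves \eqref{power} and Theorem \ref{lame_theorem}.
\end{proof}

\subsection{Independence from ramification}\label{ramification_section}
We prove Proposition \ref{independence_prop}, allowing constants to depend on $\Phi$ and $I$. As in \cite{DZ94}, each chosen value will bring with it a prime which is unramified for all earlier values. Our arguments $m/n$ have height at most $M$, while the primes must have size nearly $M^2$. We therefore find the arguments as short vectors in lattices.

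\subsubsection{An auxiliary equation}
Let $r\ge2$ be the degree of $\Phi$ in $x$, and let $a(t)$ be its leading coefficient. Then $a(t)f(t)$ is a root of the monic irreducible polynomial $\Phi_1(t,x)=a(t)^{r-1}\Phi(t,x/a(t))$.

In the function field of $\Phi_1$, pick a ramified place above $\xi$. By the Chinese remainder theorem there is an element, integral over $\C[t]$, which has a simple zero at this place and does not vanish at the other places above $\xi$. Write it as $G(t,x)/b(t)$ with $G$ and $b$ polynomials. Its characteristic polynomial
\[
\Psi(t,y)=y^r+\dots+\psi_1(t)y+\psi_0(t)\in\C[t,y]
\]
satisfies
\begin{equation}\label{resultant}
b(t)^r\,\Psi(t,y)=\prod_{x:\ \Phi_1(t,x)=0}\left(b(t)y-G(t,x)\right),
\end{equation}
where roots are counted with multiplicity. The norm $\pm\psi_0$ has a simple zero at $\xi$. Since the place is ramified, $y^2$ divides $\Psi(\xi,y)$. Thus there are polynomials $\varphi_0,\varphi_1$ with
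\begin{equation}\label{eisenstein}
\psi_0(t)=(t-\xi)\varphi_0(t),\qquad\psi_1(t)=(t-\xi)\varphi_1(t),\qquad\varphi_0(\xi)\ne0 .
\end{equation}
Let $\Delta(t)$ be the product of $a(t)$, $b(t)$ and the discriminant of $\Phi_1$ in $x$. This is a non-zero polynomial.

\subsubsection{Reduction to a number field}
Let $\mathcal A\subset\C$ be the $\Q$-algebra generated by $\xi$, the coefficients of all the polynomials above, and the inverses of $\varphi_0(\xi)$ and of the leading coefficient of $\Delta$. By the Bertini--Noether theorem \cite[Proposition 9.4.3]{FJ08}, after we invert one more element, $\Phi_1$ remains absolutely irreducible under every homomorphism $\theta:\mathcal A\to\Qbar$.

Choose $\theta$ with $\theta(\xi)\notin\Q$. If $\xi$ is algebraic, any $\theta$ will do. If $\xi$ is transcendental, Chevalley's theorem shows that all but finitely many algebraic numbers occur as $\theta(\xi)$. Extend $\theta$ to the integral closure of $\mathcal A$ in $\C$, and then to the localization of this ring at the kernel. If $t\in I\cap\Q$ and $\theta(\Delta(t))\ne0$, then $\theta(f(t))$ is defined, and $\theta(a(t))\theta(f(t))$ is a root of $\theta(\Phi_1)(t,\cdot)$.

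The map $\theta$ is $\Q$-linear, and it preserves \eqref{resultant} and \eqref{eisenstein}. We may therefore replace all the data by their images, which lie in a number field $K$. It suffices to find $\gg M^2/(\log M)^2$ vectors $(m_j,n_j)$ as in the proposition, with $\Delta(m_j/n_j)\ne0$, such that any roots $x_j$ of the polynomials $\Phi_1(m_j/n_j,\cdot)$ are linearly independent over $K$.

\subsubsection{Choice of the vectors}
For $v=(m,n)$ with $n\neq0$, let $K_v$ be the splitting field of $\Phi_1(m/n,\cdot)$ over $K$. Take the norm of $\Delta(t)$ from $K$ to $\Q$, homogenize it, clear denominators and multiply by $n$. This gives a non-zero binary form $\mathcal D(m,n)$ with integer coefficients. If $p$ is a large prime not dividing $\mathcal D(v)$, then $\Phi_1(m/n,\cdot)$ has integral coefficients and unit discriminant at each prime of $K$ above $p$. Hence
\begin{equation}\label{unramified}
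p\nmid\mathcal D(v)\quad\Longrightarrow\quad K_v/K\text{ is unramified above }p .
\end{equation}

Call $v$ \emph{exceptional} if $\mathcal D(v)=0$ or if $\Phi_1(m/n,\cdot)$ is reducible over $K$. Since $\Phi_1$ is absolutely irreducible, the exceptional vectors form a thin subset of $\Q^2$. A thin set contains $O(M^{3/2}\log M)$ integer vectors of length at most $M$, by Cohen's quantitative form of Hilbert's irreducibility theorem; see \cite[\S\S3.2--3.4]{S92}.

Let $Z=c_0M^2/\log M$, with $c_0>0$ a small constant. By Chebotarev's theorem, $\gg Z/\log Z$ primes $p\in[Z,2Z]$ split completely in $K$. For each of them fix a prime $\fp$ of $K$ above $p$. When $M$ is large, all our data are $\fp$-integral and $\varphi_0(\xi)$ is a $\fp$-unit. The lattices
\[
\Gamma_p=\{(m,n):\ord_\fp(m-\xi n)\ge1\},\qquad\Gamma_p'=\{(m,n):\ord_\fp(m-\xi n)\ge2\}
\]
have indices $p$ and $p^2$ in $\Z^2$. If $0<|v|\le M$, then $m-\xi n\ne0$, because $\xi\notin\Q$. Its norm has bounded denominator and size $O(M^C)$. So each such $v$ lies in $O(1)$ of the lattices $\Gamma_p$.

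Consequently, for a small constant $c_1>0$, at most half of the $\Gamma_p$ contain a non-zero vector shorter than $c_1(Z/\log Z)^{1/2}$. Discard those primes. By Minkowski's second theorem, each remaining $\Gamma_p$ has a basis $v_1,v_2$ of vectors of length at most $\ell=C(Z\log Z)^{1/2}$. The cone $\{n>0,\ m/n\in I\}$ contains a disc of radius $3\ell$ at distance $O(\ell)$ from the origin. This disc contains three points $v_0$, $v_0+v_1$, $v_0+v_2$ of $\Gamma_p$, and they cannot all lie in $\Gamma_p'$. Let $v_p=(m,n)$ be one which does not. If $c_0$ is small enough, then $|v_p|\le M$. As $0<n\le M<p$, the number $t_p=m/n$ satisfies
\begin{equation}\label{simple}
\ord_\fp(t_p-\xi)=1 .
\end{equation}
Finally discard the $O(M^{3/2}\log M)$ primes for which $v_p$ is exceptional. There remain $\gg M^2/(\log M)^2$ primes.

\begin{lemma}\label{ramified_lemma}
For each remaining $p$, the prime $\fp$ ramifies in $K_{v_p}$.
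\end{lemma}

\begin{proof}
Since $b(t_p)\ne0$, the roots of $\Psi(t_p,\cdot)$ lie in $K_{v_p}$, by \eqref{resultant}. By \eqref{eisenstein} and \eqref{simple},
\[
\ord_\fp\psi_0(t_p)=1,\qquad\ord_\fp\psi_1(t_p)\ge1 .
\]
Suppose that $\fp$ is unramified. At a prime above $\fp$, the valuations of the roots are then non-negative integers with sum $1$, so exactly one root is a non-unit. Up to sign, $\psi_1(t_p)$ is the sum of the products of all roots but one. Exactly one of these products is a unit, so $\psi_1(t_p)$ is a unit, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{independence_prop}]
Select primes $p_1,p_2,\dots$ from those that remain. After selecting $p_i$, delete it and all prime factors of $\mathcal D(v_{p_i})$ from the list. As $\mathcal D(v_{p_i})$ is a non-zero integer of size $O(M^C)$, each step deletes $O(1)$ primes. So the process lasts for $\gg M^2/(\log M)^2$ steps.

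Let $K_j$ be the compositum of $K$ and the fields $K_{v_{p_i}}$ with $i<j$. It is Galois over $K$, and by \eqref{unramified} it is unramified above $p_j$. Let $x_j$ be any root of $\Phi_1(t_{p_j},\cdot)$. This polynomial is irreducible over $K$, so $x_j\in K_j$ would imply $K_{v_{p_j}}\subset K_j$, contrary to Lemma \ref{ramified_lemma}. Thus $x_j\notin K_j$, whereas $x_1,\dots,x_{j-1}\in K_j$. The $x_j$ are therefore linearly independent over $K$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BJ32} H. Bohr and B. Jessen, \emph{One more proof of Kronecker's theorem}, J. London Math. Soc. \textbf{7} (1932), 274--275.

\bibitem{CK67} K. Corr\'adi and I. K\'atai, \emph{A comment on K. S. Gangadharan's paper ``Two classical lattice point problems''} (Hungarian), Magyar Tud. Akad. Mat. Fiz. Oszt. K\"ozl. \textbf{17} (1967), 89--97.

\bibitem{DZ94} R. Dvornicich and U. Zannier, \emph{Fields containing values of algebraic functions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{21} (1994), 421--443.

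\bibitem{FJ08} M. D. Fried and M. Jarden, \emph{Field arithmetic}, 3rd ed., Springer, 2008.

\bibitem{G61} K. S. Gangadharan, \emph{Two classical lattice point problems}, Proc. Cambridge Philos. Soc. \textbf{57} (1961), 699--721.

\bibitem{IKKN} A. Ivi\'c, E. Kr\"atzel, M. K\"uhleitner and W. G. Nowak, \emph{Lattice points in large regions and related arithmetic functions: recent developments in a very classic topic}, arXiv:math/0410522.

\bibitem{K88} E. Kr\"atzel, \emph{Lattice points}, Kluwer, 1988.

\bibitem{K57} S. Krupi\v cka, \emph{On the number of lattice points in multidimensional convex bodies}, Czechoslovak Math. J. \textbf{7} (1957), 524--552.

\bibitem{KNSW} M. K\"uhleitner, W. G. Nowak, J. Schoissengeier and T. D. Wooley, \emph{On sums of two cubes: an $\Omega_+$-estimate for the error term}, Acta Arith. \textbf{85} (1998), 179--195.

\bibitem{L26} Y. Lamzouri, \emph{Sharp omega results for the divisor and circle problems}, arXiv:2605.21476.

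\bibitem{L91} M. Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque \textbf{198--200} (1991), 209--230.

\bibitem{N85} W. G. Nowak, \emph{An $\Omega$-estimate for the lattice rest of a convex planar domain}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{100} (1985), 295--299.

\bibitem{N97} W. G. Nowak, \emph{Sums of two $k$-th powers: an Omega estimate for the error term}, Arch. Math. (Basel) \textbf{68} (1997), 27--35.

\bibitem{P86} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986), 355--383.

\bibitem{PW88} P. Philippon and M. Waldschmidt, \emph{Formes lin\'eaires de logarithmes sur les groupes alg\'ebriques commutatifs}, Illinois J. Math. \textbf{32} (1988), 281--314.

\bibitem{S92} J.-P. Serre, \emph{Topics in Galois theory}, Jones and Bartlett, 1992.

\bibitem{S08} K. Soundararajan, \emph{Extreme values of zeta and $L$-functions}, Math. Ann. \textbf{342} (2008), 467--486.

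\bibitem{W00} M. Waldschmidt, \emph{Diophantine approximation on linear algebraic groups}, Grundlehren Math. Wiss. 326, Springer, 2000.

\end{thebibliography}

\end{document}
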